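\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\sT}{\mathsf T}
\newcommand{\sP}{\mathsf P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Critical regularity for interactive branching]{The Critical Regularity of the Branching Rate for Interactive Super-Brownian Motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how regularly the branching rate of a super-Brownian motion must depend on the population for the martingale problem to be well posed. In dimension $d\ge2$, we construct a rate that is Lipschitz in total variation and arbitrarily close to a positive constant, and that admits two mutually singular solutions. In every dimension, we prove uniqueness for all non degenerate rates of class $C^{1+\theta}$, for any $\theta>0$. Both proofs compare the process with a frozen model, as in the parametrix method.
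\end{abstract}

\maketitle

\section{Introduction}

We consider a super-Brownian motion whose branching rate is a function of the population. Let $\M$ be the space of finite measures on $\R^d$ with the weak topology, and let $|\mu|$ be the mass of $\mu\in\M$. Given $\gamma:\M\times\R^d\to(0,\infty)$, a continuous $\M$-valued process $X$ solves the martingale problem $\mathrm{MP}(\gamma)$ if, for all $\varphi\in C_b^2(\R^d)$,
\begin{equation}\label{MP}
\begin{aligned}
X_t(\varphi)&=X_0(\varphi)+\int_0^tX_s(\tfrac12\Delta\varphi)\,ds+M_t(\varphi),\\
\langle M(\varphi)\rangle_t&=\int_0^tX_s\big(\gamma(X_s,\cdot)\varphi^2\big)\,ds,
\end{aligned}
\end{equation}
where $M(\varphi)$ is a continuous local martingale started at $0$.

When $\gamma$ does not depend on $\mu$, the log-Laplace equation identifies the law of $X$. Two kinds of interaction are also well understood, see Perkins \cite[Chapters IV and V]{Per}. A state dependent growth rate is removed by Dawson's Girsanov theorem. A state dependent motion is covered by the work of Perkins and of Donnelly and Kurtz \cite{DK}, if its coefficients are Lipschitz for the Vasershtein distance
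$$d_V(\mu,\nu)=\sup\{|\mu(\varphi)-\nu(\varphi)|:\ \|\varphi\|_\infty\le1,\ \mathrm{Lip}(\varphi)\le1\}.$$
For a state dependent branching rate, existence is due to M\'el\'eard and Roelly \cite{MR}. Uniqueness is a long-standing question, see \cite[Chapter V]{Per}, \cite{ABBP} and \cite{WYZ}.

The available results suggest that little regularity should be needed when $\gamma$ is bounded below. If $\R^d$ is replaced by a finite set, Athreya, Barlow, Bass and Perkins \cite{ABBP} prove uniqueness for continuous rates, under a non degeneracy condition on the drift. Bass and Perkins \cite{BP03,BP04} treat H\"older rates on finite and countable sets. Dawson and March \cite{DM} treat small perturbations of a constant resampling rate for Fleming--Viot processes. On the line, $X_t$ has a density and SPDE methods apply to certain rates, see \cite{JXY,LXY}. For the stochastic heat equation with non degenerate noise, Han \cite{Han} recently proved that every positive H\"older exponent gives uniqueness in law.

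We show that the situation is different when $d\ge2$, and we find the exact threshold. Write $\|\cdot\|$ for the total variation norm and $\nabla_\nu h(\mu)=h(\mu+\nu)-h(\mu)$ for $\mu,\nu\in\M$. We denote by \textbf{[H]} the following three assumptions.
\begin{trivlist}
\item[\textbf{[H-1]}] $\gamma$ is continuous on $\M\times\R^d$ and $0<\inf\gamma\le\sup\gamma<\infty$.
\item[\textbf{[H-2]}] There is $K$ such that $|\gamma(\mu,x)-\gamma(\mu',x)|\le K\|\mu-\mu'\|$ for all $\mu,\mu',x$.
\item[\textbf{[H-3]}] There are $K$ and $\theta\in(0,1]$ such that $|\nabla_\nu\nabla_{\nu'}\gamma(\mu,x)|\le K|\nu|\,|\nu'|^\theta$ for all $\mu,\nu,\nu',x$.
\end{trivlist}
Assumptions \textbf{[H-2]} and \textbf{[H-3]} say, in terms of differences, that $\gamma$ is of class $C^{1+\theta}$ in total variation. They hold for $\gamma(\mu,x)=h(\int k(x,y)\mu(dy))$ with $h\in C_b^{1+\theta}$ and $k$ bounded and continuous. In the variable $x$, only continuity is assumed.

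\begin{theorem}[\textbf{Weak Uniqueness}]\label{THM1}
Let $d\ge1$ and assume \textbf{[H]}. For every initial law, $\math{}\mathrm{MP}(\gamma)$ has a solution, which is unique in law and strong Markov.
\end{theorem}

The next result shows that \textbf{[H-3]} cannot be removed.

\begin{theorem}[\textbf{Non Uniqueness}]\label{THM2}
Let $d\ge2$, $\beta\in(0,\frac12)$ and $\eps>0$. There is a rate $\gamma:\M\to[1,1+\eps]$, independent of $x$, such that
$$|\gamma(\mu)-\gamma(\nu)|\le C\min\{\|\mu-\nu\|,\ d_V(\mu,\nu)^\beta\},\qquad\mu,\nu\in\M,$$
and such that $\mathrm{MP}(\gamma)$ has two solutions with mutually singular laws, both started from $\mu_0=\ind_{[0,1]^d}\,dx+\delta_0$.
\end{theorem}

Thus, for $d\ge2$ and $s\in(0,2]$, uniqueness holds for all rates that satisfy \textbf{[H-1]} and are of class $C^s$ in total variation if and only if $s>1$. In particular, the continuity criterion of \cite{ABBP} does not extend to super-Brownian motion, even near a constant rate.

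Theorem \ref{THM2} also bears on interactive motion. The time change $\int_0^t\gamma(X_s)ds$ turns its two solutions into distinct superprocesses with branching rate $1$ and motion generator $(2\gamma(\mu))^{-1}\Delta$. So uniform ellipticity does not allow the Lipschitz condition of \cite{DK,Per} to be weakened to a H\"older condition of order less than $1/2$. We do not determine the critical exponent when $d=1$, nor the one relative to $d_V$.

Our method resembles, in its use of freezing, the scheme used by Huang \cite{Hua} for SDEs driven by tempered stable processes, which builds on Bass and Perkins \cite{BP09} and Menozzi \cite{Men}. One freezes the coefficient along a flow, applies the difference of the two generators to the frozen model, and shows that the resulting kernel becomes small after integration. Here the proxy is a branching particle system. To estimate its resolvent, we add three small populations whose rate is frozen along the path of the main one. Pointwise, the corresponding kernel is exactly of critical size. The main step, Lemma \ref{SMOOTH}, shows that it is negligible on average. For Theorem \ref{THM2}, we freeze the rate along two deterministic flows and design $\gamma$ so that each flow sustains itself.

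Three further ingredients have known antecedents. The Poisson link between particle systems and superprocesses is classical, see Kurtz and Rodrigues \cite{KR}. The use of surviving clusters to gain regularity comes from \cite{ABBP,BP03}. That the fine structure of $X_t$ reveals the branching rate when $d\ge2$ is familiar from the exact Hausdorff measure results in \cite[Chapter III]{Per}.

\begin{remark}[On the constants and on standard facts]
The letters $C$ and $c_0$ denote positive constants that may vary from line to line and never depend on the particle scale $n$. A process \emph{has drift} $a$ if it differs from $\int_0^ta_sds$ by a martingale. We use the following facts. If $\gamma$ is bounded and continuous, $\mathrm{MP}(\gamma)$ has a solution for every initial law \cite{MR}. The martingales in \eqref{MP} extend to a martingale measure, and \eqref{MP} extends to smooth time dependent test functions \cite[Section II.5]{Per}. Processes that start from a fixed measure and satisfy \eqref{MP} with uniformly bounded predictable rates have tight laws in $C(\R_+,\M)$, by the criteria of \cite[Section II.4]{Per}.
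\end{remark}

Section \ref{SETTING} introduces the proxy and reduces uniqueness to a bound on its resolvent. Section \ref{ESTIMATES} has four parts. Subsection \ref{FROZEN} studies the frozen populations, and Subsection \ref{SMOOTHING} proves the smoothing property. Subsections \ref{PROOF1} and \ref{PROOF2} prove the two theorems.

\section{The Parametrix Setting}\label{SETTING}

Until the end of Subsection \ref{PROOF1} we assume \textbf{[H]} and set $\alpha=\theta/3$. We fix $R\ge1$, $\lambda>0$ and a nonnegative $\phi\in C_c^\infty(\R^d)$, on which constants may depend. Take a smooth $\chi:\R_+\to[0,1]$, equal to $1$ on $[0,R]$ and to $0$ on $[R+1,\infty)$. The rate
$$c(\mu,x)=\chi(|\mu|)\gamma(\mu,x)+1-\chi(|\mu|)$$
satisfies \textbf{[H]}. It equals $\gamma$ when $|\mu|\le R$, and $1$ when $|\mu|\ge R+1$.

For $n\ge1$, let $e_x=\delta_x/n$, let $\M_n$ be the set of finite sums of such atoms, and put $D_x=n\nabla_{e_x}$. A \emph{population} is an $\M_n$-valued process whose particles follow independent Brownian motions and branch as follows. Each particle carries a predictable \emph{rate} $b_t\in[0,\sup c]$. It dies with intensity $nb_t/2$ and splits in two with the same intensity. Distinct particles never branch simultaneously.

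The \emph{proxy} $(\eta_t)$ is the population in which a particle at $z$ has rate $c(\eta_t,z)$. Define on $\M_n$
$$f(\eta)=e^{-\eta(\phi)},\qquad F(\eta)=\E_\eta\int_0^\infty e^{-\lambda t}f(\eta_t)\,dt,\qquad g=\lambda F-f,$$
and the signed measure
$$\sT(\omega)(dz)=\tfrac12D_z^2F(\omega-e_z)\,\omega(dz).$$
The branching part of the generator, applied to $F$, is $\langle c,\sT\rangle(\omega)=\int c(\omega,z)\sT(\omega)(dz)$. Let $\sP_t$ be the semigroup of the particles without branching. Decomposing at the first branching time gives
\begin{equation}\label{RES}
F=\int_0^\infty e^{-\lambda t}\,\sP_t\big(f+\langle c,\sT\rangle\big)\,dt.
\end{equation}
Hence $F$ is continuous in the positions, and has drift $g-\langle c,\sT\rangle$ along the free motion. Adding the compensated jumps, we see that for any population $\omega_t$ with rates $b_t$,
\begin{equation}\label{DYNKIN}
F(\omega_t)\ \text{ has drift }\ g(\omega_t)+\big\langle b_t-c(\omega_t,\cdot),\sT(\omega_t)\big\rangle .
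\end{equation}

For $\mu\in\M$, let $\Pi_\mu\in\M_n$ be a Poisson process of intensity $n\mu$ whose points are given mass $1/n$. Write $\bar u(\mu)=\E\,u(\Pi_\mu)$. The parametrix kernel is
$$H_n(\mu)=\frac12\int\mu(dz)\,\E\Big[\big(\gamma(\mu,z)-c(\Pi_\mu+e_z,z)\big)D_z^2F(\Pi_\mu)\Big].$$

\begin{proposition}\label{REP}
Let $X$ solve $\mathrm{MP}(\gamma)$, and let $\varsigma=\inf\{s:|X_s|\ge R\}$. Then
$$\E\int_0^\varsigma e^{-\lambda s}\bar f(X_s)ds+\E\big[e^{-\lambda\varsigma}\bar F(X_\varsigma);\varsigma<\infty\big]=\E\bar F(X_0)+\E\int_0^\varsigma e^{-\lambda s}H_n(X_s)ds.$$
\end{proposition}

\begin{proof}
We may assume $|X_0|\le R$. Put $\Gamma u(\mu)=\frac12\int\mu(dz)\gamma(\mu,z)\overline{D_z^2u}(\mu)$. We claim that, for $t\ge0$,
\begin{equation}\label{POI}
\E\,\overline{\sP_{t-t\wedge\varsigma}u}(X_{t\wedge\varsigma})=\E\,\overline{\sP_tu}(X_0)+\E\int_0^{t\wedge\varsigma}\Gamma(\sP_{t-s}u)(X_s)\,ds.
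\end{equation}
First let $u(\eta)$ be the product of $1-\psi(z)$ over the particles of $\eta$, with $\psi\in C_c^\infty$ and $0\le\psi<1$. Then $\bar u(\mu)=e^{-n\mu(\psi)}$ and $D_z^2u=n^2\psi(z)^2u$, and $\sP_t$ acts by applying the heat semigroup to $\psi$. So \eqref{POI} is It\^o's formula. These functions form a multiplicative class that generates the Borel sets of $\M_n$. By the monotone class theorem and dominated convergence, \eqref{POI} holds whenever $u$ is measurable and $|u(\eta)|/(1+|\eta|)$ is bounded.

Take $u=f+\langle c,\sT\rangle$, integrate \eqref{POI} against $e^{-\lambda t}dt$, and use \eqref{RES}. The Mecke formula gives $\Gamma F-\overline{\langle c,\sT\rangle}=H_n$, and the result follows.
\end{proof}

Since $\Pi_\mu\to\mu$ as $n\to\infty$, the kernel vanishes in the limit provided the second differences of $F$ stay bounded.

\begin{lemma}[\textbf{Control of the resolvent}]\label{KEY}
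There is $C$ such that $|D_xD_yF(\eta)|\le C$ for all $n$, $x$, $y$ and $\eta\in\M_n$.
\end{lemma}

We first set up notation. Let
$$M_2=\sup|D_xD_yF(\eta)|,\qquad M_3=\sup\frac{|\nabla_{\zeta^1}\nabla_{\zeta^2}\nabla_{\zeta^3}F(\eta)|}{\max_i|\zeta^i|^{2+\alpha}},\qquad B=1+M_2+M_3,$$
where the $\zeta^i$ range over $\M_n\setminus\{0\}$. These numbers are finite for each $n$. For $r=2^k/n$, $k\ge0$, put $D_x^{(r)}=r^{-1}\nabla_{r\delta_x}$. Since $D_x^{(2r)}=D_x^{(r)}+(2r)^{-1}\nabla_{r\delta_x}^2$, doubling $r$ changes $D_x^{(r)}D_y^{(r)}F$ by at most $CM_3r^\alpha$. Summing over scales gives the first of the bounds
\begin{equation}\label{STATIC}
|D_xD_yF-D_x^{(r)}D_y^{(r)}F|\le CM_3r^\alpha,\qquad|\nabla_\zeta D_xD_yF|\le CM_3|\zeta|^\alpha .
\end{equation}
The second follows by taking $|\zeta|\le r<2|\zeta|$. Taking $1\le r<2$ shows that $B\le C(1+M_3)$.

For $1/n\le\rho\le1$, a \emph{$\rho$-system} consists of the proxy $\eta_t$ and three added populations $\zeta^1_t,\zeta^2_t,\zeta^3_t$ whose total mass never exceeds $\rho$. The added particles may have any rates, and do not affect the rate of $\eta$. We call them \emph{frozen} when their rate is $c(\eta_t,\cdot)$. We set
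$$G_t=\nabla_{\zeta_t^2}\nabla_{\zeta_t^3}F(\,\cdot+\zeta_t^1),\qquad\Theta_t=\int\eta_t(dz)\,|D_z^2G_t(\eta_t-e_z)|,$$
and write $\Theta^{(1)},\Theta^{(2)},\Theta^{(3)}$ for the versions of $\Theta$ given by cyclic permutations of the indices. By \eqref{STATIC},
\begin{equation}\label{GB}
\begin{gathered}
|G_t|\le B\rho^2,\qquad|D_xG_t|\le CB\rho^{1+\alpha},\qquad|D_xD_yG_t|\le CB\rho^\alpha,\\
|\nabla_\xi D_xD_yG_t|\le CB|\xi|^\alpha\quad(\xi\in\M_n).
\end{gathered}
\end{equation}

\begin{proof}[Proof of Lemma \ref{KEY}]
We use Lemmas \ref{MOM}, \ref{DRIFT} and \ref{SMOOTH}, which are proved in the next section. Fix $\eta,\zeta^1,\zeta^2,\zeta^3$ and put $\rho=\max_i|\zeta^i|$. Run the proxy from $\eta$. Given its path, run three independent frozen populations from the $\zeta^i$. Let $W_t=\nabla_{\zeta_t^1}\nabla_{\zeta_t^2}\nabla_{\zeta_t^3}F(\eta_t)$. For constants $L'\ge L\ge4$, let
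$$\sigma=L\rho\wedge\inf\Big\{t:\sum_i|\zeta_t^i|\ge L'\rho\Big\},\qquad\bar\rho=2L'\rho .$$
The quantity $W_t$ vanishes as soon as one added population is extinct. Conditional independence and Lemma \ref{MOM} therefore give
$$\E|W_{L\rho}|\le CM_3L^{-2}\rho(L\rho)^{1+\alpha}=CL^{\alpha-1}M_3\rho^{2+\alpha}.$$
By Doob's inequality and Lemma \ref{MOM}, $\PP(\sigma<L\rho)\le CL^2L'^{-3}$. Also $|W_\sigma|\le M_3\bar\rho^{2+\alpha}$. Choosing $L$ and then $L'$ large, we obtain
$$\E|W_\sigma|\le\tfrac14M_3\rho^{2+\alpha}.$$

If $\bar\rho\le1$ and we switch off the branching of the added particles after $\sigma$, we get a $\bar\rho$-system. By Lemma \ref{DRIFT}(iii),
$$|W_0-\E W_\sigma|\le CB\bar\rho^{2+\theta}+C\bar\rho\sum_i\E\int_0^{\bar\rho}\ind_{\{|\eta_t|\le R+1\}}\Theta_t^{(i)}dt .$$
Since $\theta>\alpha$, Lemma \ref{SMOOTH} yields $\rho_1>0$, independent of $n$, such that the right side is at most $\frac14(1+M_3)\rho^{2+\alpha}$ when $\rho\le\rho_1$. When $\rho>\rho_1$ we use $|W_0|\le8/\lambda$. Therefore
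$$M_3\le\max\big\{8\lambda^{-1}\rho_1^{-2-\alpha},\ \tfrac12(1+M_3)\big\}.$$
As $M_3$ is finite, it is bounded uniformly in $n$, and so is $M_2$.
\end{proof}

\section{Proof of the estimates}\label{ESTIMATES}

\subsection{Estimates on the Frozen Populations}\label{FROZEN}

\begin{lemma}\label{MOM}
Let $\zeta_t$ be a population with initial mass $m\ge1/n$. The mean of $\zeta_t$ is the heat flow of $\zeta_0$, and $\E|\zeta_t|^p\le C_p\,m(m+t)^{p-1}$ for $p\ge1$. If the rates are at least $\inf c$, then $\PP(\zeta_t\ne0)\le Cm/t$.
\end{lemma}

\begin{proof}
The branching is critical, which gives the mean. For an integer $p\ge2$, the drift of $|\zeta_t|^p$ is at most $C_p|\zeta_t|^{p-1}$, because $|\zeta_t|\ge1/n$ before extinction. Induction and H\"older's inequality give the moments.

Let $q(t)=1-(1+nt\inf c/2)^{-1}$. This is the probability that the family of one particle with constant rate $\inf c$ is extinct at time $t$. Since $k\mapsto1-q^k$ is concave, $1-q(t-s)^{n|\zeta_s|}$ is a supermartingale on $[0,t]$. Hence $\PP(\zeta_t\neq0)\le nm(1-q(t))\le Cm/t$.
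\end{proof}

\begin{lemma}\label{DRIFT}
In a $\rho$-system, the following bounds hold for the absolute values of the drifts.
\begin{enumerate}
\item[(i)] The drift of $G_t(\eta_t)$ is at most $CB\rho^{1+\alpha}$.
\item[(ii)] If $\xi_t\le\eta_t$ is the family descending from one particle of the proxy, the drift of $G_t(\eta_t)-G_t(\eta_t-\xi_t)$ is at most $CB(\rho|\xi_t|^\alpha+\rho^\alpha|\xi_t|)$.
\item[(iii)] While the added particles are frozen, the drift of $\nabla_{\zeta^1_t}\nabla_{\zeta^2_t}\nabla_{\zeta^3_t}F(\eta_t)$ is at most $CB\rho^{1+\theta}+C\rho\,\ind_{\{|\eta_t|\le R+1\}}\sum_i\Theta^{(i)}_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
We drop the index $t$ and write $\nabla_i=\nabla_{\zeta^i}$. Suppose first that the added particles are frozen. By \eqref{DYNKIN}, each term $F(\omega)$ has drift
$$\Sigma(\omega)=g(\omega)+\langle h(\omega),\sT(\omega)\rangle,\qquad h(\omega)=c(\eta,\cdot)-c(\omega,\cdot).$$
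The three drifts are thus $\nabla_2\nabla_3\Sigma(\eta+\zeta^1)$, $\nabla_\xi\nabla_2\nabla_3\Sigma(\eta-\xi+\zeta^1)$ and $\nabla_1\nabla_2\nabla_3\Sigma(\eta)$. Since $|\nabla_\zeta\nabla_{\zeta'}g|\le CB|\zeta||\zeta'|$, the contributions of $g$ obey the stated bounds.

If $|\eta-\xi|\ge R+1$, where $\xi=0$ in (i) and (iii), then $h$ vanishes on all the configurations involved. In the remaining cases, the computations below only involve masses at most $R+3$. For these, \eqref{STATIC} gives
$$\|\sT\|\le CB,\qquad\|\nabla_\zeta\sT\|\le CB|\zeta|^\alpha\quad(|\zeta|\le1).$$
By \textbf{[H]}, $\|h(\omega)\|_\infty\le C\|\omega-\eta\|$, $\|\nabla_\zeta h\|_\infty\le C|\zeta|$ and $\|\nabla_\zeta\nabla_{\zeta'}h\|_\infty\le C|\zeta||\zeta'|^\theta$. For a set $J$ of increments we use the product rule
$$\nabla_J\langle h,\sT\rangle=\sum_{I\subset J}\Big\langle\nabla_Ih,\ \nabla_{J\setminus I}\sT\Big(\cdot+\sum_{\zeta\in I}\zeta\Big)\Big\rangle .$$

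With $J=\{\zeta^2,\zeta^3\}$ it gives
$$|\nabla_2\nabla_3\Sigma(\eta-\xi+\zeta^1)|\le CB\rho^\alpha(\rho+|\xi|).$$
Taking $\xi=0$ proves (i). Bounding the two drifts separately proves (ii) when $|\xi|>\rho$. When $|\xi|\le\rho$, take $J=\{\xi,\zeta^2,\zeta^3\}$. The terms with $\xi\notin I$ are at most $CB\rho|\xi|^\alpha$. The terms with $\xi\in I$ contain a further difference, on $h$ or on $\sT$, and are at most $CB|\xi|\rho^\alpha$. This proves (ii).

For (iii), take $J=\{\zeta^1,\zeta^2,\zeta^3\}$. The term $I=\emptyset$ vanishes because $h(\eta)=0$. The terms with $|I|\ge2$ are at most $CB\rho^{1+\theta}$. The term $I=\{\zeta^1\}$ is at most $C\rho\|\nabla_2\nabla_3\sT(\eta+\zeta^1)\|$. The part of this measure carried by the particles of $\eta$ has norm at most $\Theta/2$, and the part carried by the added particles has norm at most $CB\rho$. The other two terms are symmetric.

Finally, let the added particles have general rates $b$. Each added particle $z$ present in $\omega$ adds $\frac1{2n}(b-c(\eta,z))D_z^2F(\omega-e_z)$ to the drift of $F(\omega)$. In (i), at least one of $\nabla_2,\nabla_3$ acts on this term, and in (ii) so does $\nabla_\xi$. By \eqref{STATIC}, the extra drifts are at most $CB\rho^{1+\alpha}$ and $CB\rho|\xi|^\alpha$.
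\end{proof}

Although $c$ is only continuous in space, the Brownian motion provides spatial regularity.

\begin{lemma}\label{SPACE}
Let $G=\nabla_{\zeta^2}\nabla_{\zeta^3}F(\cdot+\zeta^1)$, with $\sum_i|\zeta^i|\le\rho$ and $1/n\le\rho\le1/3$. Then
$$|D_zD_yG-D_y^2G|\le CB\rho^\alpha\big(|z-y|/\sqrt\rho\big)^{\alpha/8}.$$
\end{lemma}

\begin{proof}
Put $u=|z-y|/\sqrt\rho$. By \eqref{GB} we may assume $0<u\le1$. Let $r$ be the smallest number $2^k/n$, $k\ge0$, with $r\ge\rho u^{1/8}$. Then $r\le2\rho$.

Run the proxy from an arbitrary $\eta$ for time $s=u\rho$, and let the $\zeta^i$ move without branching. Let $\xi$ and $\xi'$ be two more non branching populations, started from $r\delta_z$ and $r\delta_y$ and independent of the rest. Merging either of them with $\zeta^1$ gives a $3\rho$-system. By Lemma \ref{DRIFT}(i),
$$|G(\eta+r\delta_z)-\E G_s(\eta_s+\xi_s)|\le CBs\rho^{1+\alpha},$$
and likewise for $y$ and $\xi'$. Coupling the Gaussian positions at time $s$ particle by particle, we can arrange that $\E\|\xi_s-\xi'_s\|\le Cr|z-y|/\sqrt s\le C\rho\sqrt u$. The bound on $D_xG_s$ in \eqref{GB} now gives
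$$|G(\eta+r\delta_z)-G(\eta+r\delta_y)|\le CB\rho^{2+\alpha}\sqrt u .$$
Applying this at $\eta$ and at $\eta+r\delta_y$, we get $|D_z^{(r)}D_y^{(r)}G-D_y^{(r)}D_y^{(r)}G|\le CB\rho^\alpha u^{1/4}$. If $r=1/n$, this is enough. Otherwise $r\le2\rho u^{1/8}$, and we conclude by \eqref{STATIC}.
\end{proof}

\subsection{The Smoothing Property}\label{SMOOTHING}

By \eqref{GB}, $\Theta_t\le CB\rho^\alpha|\eta_t|$. This bound has the right order in $\rho$, but its constant is not small. We improve it on average.

\begin{lemma}\label{SMOOTH}
For every $\eps_0>0$ there is $\rho_0>0$ such that, for all $n$ and all $\rho$-systems with $\rho\le\rho_0$,
$$\E\int_0^\rho\ind_{\{|\eta_t|\le R+1\}}\Theta_t\,dt\le\eps_0B\rho^{1+\alpha}.$$
\end{lemma}

The proof uses two energy estimates. The first shows that $D_zG$ is small at a typical particle $z$. Removing a young family therefore changes $G$ very little. The second shows that this change is also insensitive to the deaths of nearby relatives, which forces $D_z^2G$ to be small.

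\begin{proof}
Restarting at the first time when $|\eta_t|\le R+1$, we may assume $|\eta_0|\le R+1$. Then $\E|\eta_t|\le R+1$ for all $t$. We divide $G$ and $\Theta$ by $B$, so that $B$ disappears from the estimates. Fix $\eps\in(0,1/4)$ and set
$$\ell=\eps\rho,\qquad r=\eps^{3/\alpha}\rho .$$
It suffices to prove that $\E\int_0^\rho\Theta_tdt\le C\eps^{\alpha/16}\rho^{1+\alpha}$ for $\rho$ small, depending on $\eps$ only, with $C$ independent of $\eps$.

\medskip\noindent\textbf{Step 1: first energy estimate.}
Apply It\^o's formula to $G_t(\eta_t)^2$. By \eqref{GB} and Lemma \ref{DRIFT}(i), the expected quadratic variation of $G_t(\eta_t)$ on $[0,4\rho]$ is at most $C\rho^4$. Keeping only the deaths and births in $\eta$, whose rates are bounded below, we get
\begin{equation}\label{EN1}
\E\int_0^{4\rho}\!\!\int\eta_t(dz)\Big(|D_zG_t(\eta_t-e_z)|^2+|D_zG_t(\eta_t)|^2\Big)dt\le C\rho^4 .
\end{equation}
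Since $D_z^2G(\eta-e_z)=n(D_zG(\eta)-D_zG(\eta-e_z))$, this implies $\E\int_0^\rho\Theta_tdt\le Cn\rho^{5/2}$. If $nr<1$, the bound is at most $C\eps^{-3/\alpha}\rho^{3/2}$, which suffices because $\alpha<1/2$. From now on we assume $nr\ge1$.

\medskip\noindent\textbf{Step 2: second energy estimate.}
Fix $u\in[0,\rho]$. For $s\ge u$, let $\xi_s^i$ be the families descending from the particles of $\eta_u$, and put $U_s^i=G_s(\eta_s)-G_s(\eta_s-\xi_s^i)$. By Lemma \ref{MOM},
\begin{equation}\label{FAM}
\E\sum_i|\xi_s^i|^p\le C_pr^{p-1},\qquad p\ge1,\quad u\le s\le u+3r .
\end{equation}
The death of a particle $y$ outside $\xi_s^i$ changes $U^i$ by $-J_s^i(y)/n$, where
$$J_s^i(y)=D_y\nabla_{\xi_s^i}G_s(\eta_s-\xi_s^i-e_y).$$
Let $\mathcal E_{u,s}=\sum_i\int(\eta_s-\xi_s^i)(dy)|J_s^i(y)|^2$. Apply It\^o's formula to $r^{-1}(u+3r-s)(U_s^i)^2$ on $[u,u+3r]$. The terminal value is zero and the initial value is nonnegative. With Lemma \ref{DRIFT}(ii), we get
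\begin{equation}\label{EN2a}
\E\int_{u+r}^{u+2r}\mathcal E_{u,s}ds\le C\,\E\int_u^{u+3r}\sum_i\Big(\frac{|U_s^i|^2}r+|U_s^i|\big(\rho|\xi_s^i|^\alpha+\rho^\alpha|\xi_s^i|\big)\Big)ds .
\end{equation}
Remove the particles of $\xi_s^i$ one at a time. By \eqref{GB},
$$|U_s^i|\le a_s^i+C\rho^\alpha|\xi_s^i|^2,\qquad a_s^i:=\int\xi_s^i(dz)|D_zG_s(\eta_s-e_z)|\le C\rho^{1+\alpha}|\xi_s^i| .$$
So the $i$-th summand in \eqref{EN2a} is at most
$$C\rho^{1+\alpha}a_s^i\Big(1+\frac{|\xi_s^i|}r\Big)+C\Big(\frac{\rho^{2\alpha}|\xi_s^i|^4}r+\rho^{1+\alpha}|\xi_s^i|^{2+\alpha}+\rho^{2\alpha}|\xi_s^i|^3\Big).$$
By the Cauchy--Schwarz inequality and \eqref{FAM}, the expectation of the sum over $i$ is at most
$$C\rho^{1+\alpha}\Big(\E\int\eta_s(dz)|D_zG_s(\eta_s-e_z)|^2\Big)^{1/2}+C\rho^{1+\alpha}r^{1+\alpha}.$$
Integrating in $s$ and $u$ and using \eqref{EN1}, we arrive at
\begin{equation}\label{EN2}
\int_0^\rho du\int_{u+r}^{u+2r}\E\,\mathcal E_{u,s}\,ds\le Cr\rho^{2+\alpha}\big(\rho^{3/2}+r^{1+\alpha}\big).
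\end{equation}

\medskip\noindent\textbf{Step 3: from relatives to the diagonal.}
Let $u\in[\ell,\rho]$ and $s\in[u+r,u+2r]$. We drop the index $s$. Put $w(x)=(|x|/\sqrt\rho)^{\alpha/8}$, which is subadditive. By \eqref{GB} and Lemma \ref{SPACE}, for a particle $y$ outside $\xi^i$,
\begin{equation}\label{TAYLOR}
|\xi^i|\,|D_y^2G(\eta-e_y)|\le|J^i(y)|+C|\xi^i|^{1+\alpha}+C\rho^\alpha\int\xi^i(dz)w(z-y).
\end{equation}
Group the particles of $\eta$ into \emph{clans} $\Xi$, according to their ancestor at time $u-\ell$. Let $x_\Xi$ be the position of that ancestor at that time. Each clan is a union of families. By Lemma \ref{MOM}, the expected number of nonempty clans is at most $C/\ell$, and that of nonempty families is at most $C/r$. Moreover,
\begin{equation}\label{SPREAD}
\E\sum_\Xi\int\Xi(dz)w(z-x_\Xi)\le C(\ell/\rho)^{\alpha/16}=C\eps^{\alpha/16}.
\end{equation}
The clans of mass less than $\eps\ell$ have expected total mass at most $C\eps$. They contribute at most $C\eps\rho^\alpha$ to $\E\Theta_s$.

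Let $\Xi$ be a clan with $|\Xi|\ge\eps\ell$, made of $N_\Xi$ nonempty families. For $y\in\Xi$, sum \eqref{TAYLOR} over the families of $\Xi$ that do not contain $y$. For the family $\xi^i$ that contains $y$, use $|\xi^i||D_y^2G|\le C\rho^\alpha|\xi^i|$. Then divide by $|\Xi|$ and integrate against $\Xi(dy)$. By the Cauchy--Schwarz inequality,
\begin{align*}
\int\Xi(dy)|D_y^2G(\eta-e_y)|\le{}&\Big(\frac{N_\Xi}{\eps\ell}\Big)^{1/2}\Big(\sum_{\xi^i\subset\Xi}\int(\Xi-\xi^i)(dy)|J^i(y)|^2\Big)^{1/2}\\
&+C\sum_{\xi^i\subset\Xi}\Big(|\xi^i|^{1+\alpha}+\frac{\rho^\alpha|\xi^i|^2}{\eps\ell}\Big)+C\rho^\alpha\int\Xi(dz)w(z-x_\Xi).
\end{align*}
Sum over the clans, and use \eqref{FAM}, \eqref{SPREAD}, $r^\alpha=\eps^3\rho^\alpha$ and $r/(\eps\ell)\le\eps$. This gives
$$\E\Theta_s\le C\eps^{\alpha/16}\rho^\alpha+C(\eps\ell r)^{-1/2}(\E\,\mathcal E_{u,s})^{1/2}.$$
For $s\in[\ell+2r,\rho]$, average over $u\in[s-2r,s-r]$, then integrate in $s$ and apply \eqref{EN2}. The times $s\le\ell+2r$ contribute at most $C\eps\rho^{1+\alpha}$. We obtain
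$$\E\int_0^\rho\Theta_sds\le C\rho^{1+\alpha}\Big(\eps^{\alpha/16}+\big(\eps+\eps^{-2-3/\alpha}\rho^{1/2-\alpha}\big)^{1/2}\Big).$$
For $\rho$ small, this is the required bound.
\end{proof}

\subsection{Proof of Theorem \ref{THM1}: Weak Uniqueness}\label{PROOF1}

Only uniqueness and the Markov property need a proof. Let $|\mu|\le R$, so that $c(\mu,\cdot)=\gamma(\mu,\cdot)$. By Lemma \ref{KEY},
$$|H_n(\mu)|\le C\int\mu(dz)\,\E|c(\mu,z)-c(\Pi_\mu+e_z,z)|.$$
The right side is bounded, and tends to $0$ as $n\to\infty$ by the law of large numbers and the continuity of $c$. Similarly, $\bar f(\mu)\to e^{-\mu(\phi)}$.

Let $X$ be any solution. Its mass is a nonnegative local martingale, so $\PP(\varsigma<\infty)\le\E[1\wedge(|X_0|/R)]$. Proposition \ref{REP} and dominated convergence give
$$\limsup_{n\to\infty}\Big|\int_0^\infty e^{-\lambda s}\,\E e^{-X_s(\phi)}ds-\E\bar F(X_0)\Big|\le\frac2\lambda\,\E\Big[1\wedge\frac{|X_0|}R\Big].$$
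The number $\E\bar F(X_0)$ depends on $X$ only through its initial law. Compare two solutions with the same initial law and let $R\to\infty$. They give the same value to the integral above, for all $\lambda$ and $\phi$. By continuity of the paths, their one-dimensional distributions agree. Since this holds for every initial law, \cite[Theorem 4.4.2]{EK} gives uniqueness in law and the strong Markov property. \qed

\subsection{Proof of Theorem \ref{THM2}: Non Uniqueness}\label{PROOF2}

Let $\kappa=\beta/(2-2\beta)\in(0,1/2)$ and fix $\kappa'\in(\kappa,1/2)$. We compare the two frozen rates
$$b^-(s)=1,\qquad b^+(s)=1+s^\kappa .$$
At time $t$, a suitable statistic of $X_t$ separates them by an amount of order $t^\kappa$, while its fluctuations are of order $t^{1/2}$. The rate $\gamma$ will read this statistic and reproduce the frozen rate that it detects. The atom of $\mu_0$ will serve as a clock.

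\medskip\noindent\textbf{Step 1: two statistics.}
We regard functions on $\T=\R^2/\mathbb Z^2$ as periodic functions of the first two coordinates of $\R^d$. Then $\mu_0(\psi)=\int_\T\psi+\psi(0)$. Let
$$p_r(x)=\frac1{2\pi r}\sum_{k\in\mathbb Z^2}e^{-|x-k|^2/2r}$$
be the heat kernel of $\T$. For $r\le2$ we have the standard estimates
\begin{gather*}
\|p_r\|_\infty\le C/r,\qquad 2\pi rp_r(0)=1+O(r),\qquad\|p_r\|_{L^2}^2\ge c_0/r,\qquad\int_\T p_r^{1/2}\le C\sqrt r,\\
\|\partial_rp_r\|_{L^1}\le C/r,\qquad\|\partial_xp_r\|_{L^1}+r\|\partial_xp_r\|_\infty\le Cr^{-1/2}.
\end{gather*}
For $r\le1$ define
$$Y_r(\mu)=\int_\T e^{-\mu(p_r(\cdot-a))}da,\qquad Z_r(\mu)=2\pi r\,\mu(p_r).$$
These estimates give
\begin{equation}\label{LIP}
|Y_r(\mu)-Y_r(\nu)|+|Z_r(\mu)-Z_r(\nu)|\le C\min\{\|\mu-\nu\|,\ r^{-1/2}d_V(\mu,\nu)\}.
\end{equation}

\medskip\noindent\textbf{Step 2: the frozen flows.}
For $t\le1$, let $v^\pm=v^{\pm,t}$ be the nonnegative solutions on $[0,t]\times\T$ of
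$$\partial_sv+\tfrac12\Delta v=\tfrac12b^\pm(s)v^2,\qquad v_t=p_t,$$
and put $y_t^\pm=\exp(-\int_\T v_0^\pm)$. The maximum principle gives $v_s^\pm\le p_{2t-s}\le C/t$. The Feynman--Kac formula then gives $v_s^\pm\ge c_0p_{2t-s}$. The difference $w=v^--v^+$ satisfies
$$\partial_sw+\tfrac12\Delta w=\tfrac12(v^-+v^+)w-\tfrac12s^\kappa(v^+)^2,\qquad w_t=0 .$$
The potential is at most $C/t$, so
$$\int_\T w_0\ge c_0\int_0^ts^\kappa\|v_s^+\|_{L^2}^2ds\ge c_0t^\kappa.$$
Since $\int_\T v_0^\pm\le1$, there is $\delta>0$ such that
\begin{equation}\label{GAP}
y_t^+-y_t^-\ge3\delta t^\kappa,\qquad t\le1 .
\end{equation}

The flow with rate $b^-$ is autonomous and is a contraction in $L^1(\T)$. Started from $p_r$, it loses mass at speed at most $C/r$. Together with the bound on $\partial_rp_r$, this gives a constant $C_0$ such that
\begin{equation}\label{SCALE}
|Y_r(\mu)-Y_t(\mu)|+|y_r^--y_t^-|\le C_0|t/r-1|
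\end{equation}
whenever $|\mu|\le3$, $t\le1/2$ and $t/2\le r\le2t$.

\medskip\noindent\textbf{Step 3: the rate.}
Let $L=\max(28,7C_0)$, and choose $r_0\in(0,1/2]$ with $r_0^\kappa\le\eps$. Define
$$\gamma(\mu)=1+\sup_{0<r\le r_0}\min\Big\{r^\kappa,\ \delta^{-1}\Big(Y_r(\mu)-y_r^--L\big|Z_r(\mu)-\tfrac12\big|-\delta r^\kappa\Big)^+\Big\}.$$
Then $1\le\gamma\le\min(1+\eps,2)$. The regularity claimed in the theorem follows from \eqref{LIP} and from $\min(r^\kappa,r^{-1/2}x)\le x^\beta$.

Let $t\le r_0$. Taking $r=t$ in the supremum, we see that
\begin{equation}\label{ON}
Y_t(\mu)-y_t^--L|Z_t(\mu)-\tfrac12|\ge2\delta t^\kappa\quad\Longrightarrow\quad\gamma(\mu)\ge1+t^\kappa .
\end{equation}
Next suppose that $|\mu|\le3$, $|Z_t(\mu)-\frac12|\le\frac1{28}$ and $Z_t(\mu)-Z_{t/2}(\mu)\ge\frac17$. We claim that
\begin{equation}\label{OFF}
Y_t(\mu)-y_t^-+L|Z_t(\mu)-\tfrac12|\le\tfrac12\delta t^\kappa\quad\Longrightarrow\quad\gamma(\mu)=1 .
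\end{equation}
Indeed, $Z_r(\mu)$ is a convex nonincreasing function of $1/r$. Comparison with the chord between $1/t$ and $2/t$ gives
$$|Z_r-Z_t|\ge\tfrac17\min(1,|t/r-1|).$$
If $r\notin[t/2,2t]$, then $L|Z_r-\frac12|\ge1\ge Y_r$, so the $r$-th term of the supremum vanishes. If $r\in[t/2,2t]$, then \eqref{SCALE} gives
$$Y_r-y_r^--L|Z_r-\tfrac12|\le Y_t-y_t^-+L|Z_t-\tfrac12|\le\delta r^\kappa,$$
and this term vanishes too.

\medskip\noindent\textbf{Step 4: comparison with the frozen flows.}
Let $X$ start from $\mu_0$ and satisfy \eqref{MP} with any predictable rate $\gamma_s\in[1,2]$ that does not depend on $x$. Fix $t\le r_0$ and write $v_s^a=v_s^{\pm,t}(\cdot-a)$. It\^o's formula for $\int_\T e^{-X_s(v_s^a)}da$ gives
\begin{gather*}
Y_t(X_t)=\int_\T e^{-\mu_0(v_0^a)}da+\int_0^t(\gamma_s-b^\pm(s))\,\Lambda_s^{\pm,t}\,ds+N^\pm_t,\\
\Lambda_s^{\pm,t}=\frac12\int_\T X_s\big((v_s^a)^2\big)e^{-X_s(v_s^a)}da\in[0,C/t].
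\end{gather*}
Here $N_t^\pm$ is a stochastic integral against the martingale measure, with integrand bounded by $\int_\T v_s^\pm\le1$. The first term is $y_t^\pm+O(\sqrt t)$, because the atom of $\mu_0$ changes it by at most $\int_\T\min(1,p_{2t})\le C\sqrt t$.

In the same way, $|X_t|-2$, $Z_t(X_t)-\frac12$ and $Z_{t/2}(X_t)-\frac13$ are, up to $O(t)$, stochastic integrals over $[0,t]$ with bounded integrands. By the Burkholder inequality, all five integrals have $p$-th moments at most $C_pt^{p/2}$. They can be taken jointly measurable in $t$ and the sample point, through the identities that define them.

Call $t$ \emph{bad} if one of the five exceeds $t^{\kappa'}$ in absolute value, and \emph{good} otherwise. Taking $p$ large, we get $\PP(t\text{ is bad})\le Ct^3$. For $t_0\le r_0$, let $\Omega_{t_0}$ be the event that, for every $t\le t_0$, the bad times in $[0,t]$ have measure at most $t^2$. Markov's inequality at the times $2^{-j}t_0$ gives $\PP(\Omega_{t_0})\ge1-Ct_0^2$.

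Put
$$I^-(t)=\int_0^t(\gamma_s-1)\,ds,\qquad I^+(t)=\int_0^t(1+s^\kappa-\gamma_s)^+ds .$$
At a good time $t$, since $\Lambda^{\pm,t}\ge0$,
$$y_t^+-CI^+(t)/t-Ct^{\kappa'}\le Y_t(X_t)\le y_t^-+CI^-(t)/t+Ct^{\kappa'}.$$
Combine this with \eqref{GAP}, \eqref{ON} and \eqref{OFF}, and recall that $\kappa'>\kappa$. There is $t_1\in(0,r_0]$, independent of $X$, such that at every good time $t\le t_1$,
\begin{equation}\label{FEED}
\begin{aligned}
I^-(t)\le2t^2&\ \Longrightarrow\ \gamma(X_t)=1,\\
I^+(t)\le2t^2&\ \Longrightarrow\ \gamma(X_t)\ge1+t^\kappa .
\end{aligned}
\end{equation}

\medskip\noindent\textbf{Step 5: the two solutions.}
For $k\ge1$, let $X^{k,-}$ and $X^{k,+}$ be super-Brownian motions from $\mu_0$ with constant rates $1$ and $2$ up to time $1/k$. Continue each of them by a solution of $\mathrm{MP}(\gamma)$. For $X^{k,\pm}$, the function $I^\pm$ vanishes on $[0,1/k]$.

Let $t_0\le t_1$. On $\Omega_{t_0}$ we have $I^\pm(t)<2t^2$ for all $t\in(0,t_0]$. Otherwise, let $t_*\in(1/k,t_0]$ be the first positive time of equality. By \eqref{FEED}, the integrand of $I^\pm$ vanishes at all good times before $t_*$. It is at most $1$ at bad times. Hence $I^\pm(t_*)\le t_*^2$, a contradiction.

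By tightness, the laws of $X^{k,\pm}$ have limit points $\PP^\pm$. These solve $\mathrm{MP}(\gamma)$ from $\mu_0$, because $\gamma$ is continuous, the masses have bounded moments, and the rate was changed only on $[0,1/k]$. The functional
$$S(t_0)=\int_0^{t_0}(\gamma(X_s)-1)\,ds$$
is continuous on path space, and differs from $I^-(t_0)$ by at most $1/k$. Also $I^-(t_0)\ge t_0^{1+\kappa}/(1+\kappa)-I^+(t_0)$. Therefore, for all small $t_0$,
$$\PP^-\big(S(t_0)\le3t_0^2\big)\ge1-Ct_0^2,\qquad\PP^+\big(S(t_0)\ge\tfrac12t_0^{1+\kappa}\big)\ge1-Ct_0^2 .$$
The two events are disjoint when $t_0$ is small. Letting $t_0\to0$ shows that $\PP^-$ and $\PP^+$ are mutually singular. \qed

\begin{thebibliography}{99}

\bibitem{ABBP} S. R. Athreya, M. T. Barlow, R. F. Bass and E. A. Perkins, Degenerate stochastic differential equations and super-Markov chains, \emph{Probab. Theory Related Fields} 123 (2002), 484--520.

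\bibitem{BP03} R. F. Bass and E. A. Perkins, Degenerate stochastic differential equations with H\"older continuous coefficients and super-Markov chains, \emph{Trans. Amer. Math. Soc.} 355 (2003), 373--405.

\bibitem{BP04} R. F. Bass and E. A. Perkins, Countable systems of degenerate stochastic differential equations with applications to super-Markov chains, \emph{Electron. J. Probab.} 9 (2004), 634--673.

\bibitem{BP09} R. F. Bass and E. A. Perkins, A new technique for proving uniqueness for martingale problems, \emph{Ast\'erisque} 327 (2009), 47--53.

\bibitem{DM} D. A. Dawson and P. March, Resolvent estimates for Fleming--Viot operators and uniqueness of solutions to related martingale problems, \emph{J. Funct. Anal.} 132 (1995), 417--472.

\bibitem{DK} P. Donnelly and T. G. Kurtz, Particle representations for measure-valued population models, \emph{Ann. Probab.} 27 (1999), 166--205.

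\bibitem{EK} S. N. Ethier and T. G. Kurtz, \emph{Markov Processes: Characterization and Convergence}, Wiley, 1986.

\bibitem{Han} Y. Han, Weak uniqueness for the stochastic heat equation with nondegenerate diffusion: the full H\"older regime, arXiv:2611.07310.

\bibitem{Hua} L. Huang, Density estimates for SDEs driven by tempered stable processes, arXiv preprint, 2015.

\bibitem{JXY} L. Ji, J. Xiong and X. Yang, Well-posedness of the martingale problem for super-Brownian motion with interactive branching, arXiv:2303.05832.

\bibitem{KR} T. G. Kurtz and E. R. Rodrigues, Poisson representations of branching Markov and measure-valued branching processes, \emph{Ann. Probab.} 39 (2011), 939--984.

\bibitem{LXY} P.-S. Li, J. Xiong and X. Yang, Well-posedness and particle approximation for a stochastic heat equation with density-dependent branching noise, arXiv:2612.06210.

\bibitem{MR} S. M\'el\'eard and S. Roelly, Interacting measure branching processes. Some bounds for the support, \emph{Stochastics Stochastics Rep.} 44 (1993), 103--121.

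\bibitem{Men} S. Menozzi, Parametrix techniques and martingale problems for some degenerate Kolmogorov equations, \emph{Electron. Commun. Probab.} 16 (2011), 234--250.

\bibitem{Per} E. A. Perkins, Dawson--Watanabe superprocesses and measure-valued diffusions, in \emph{Lectures on Probability Theory and Statistics (Saint-Flour, 1999)}, Lecture Notes in Math. 1781, Springer, 2002.

\bibitem{WYZ} L. Wang, X. Yang and X. Zhou, A distribution-function-valued SPDE and its applications, arXiv:1603.05872.

\end{thebibliography}

\end{document}
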